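\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title[Flows expanded by support function and curvature function]{Flows Expanded By Support Function And Curvature Function: The Sharp Range Of Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed star-shaped hypersurfaces in $\R^{n+1}$ expanding with speed $u^\alpha f^{-\beta}$, where $u$ is the support function and $f$ is a concave curvature function of degree one. Ding and Li proved convergence to a sphere for $\alpha\le0<\beta\le1-\alpha$. We remove the condition $\alpha\le0$ whenever $|\ka|\,\p f/\p\ka_i\ge c_0f$, in particular for $f=\sigma_k^{1/k}$ and every $k$. The resulting range is optimal. For curvature quotients, on the other hand, every $\alpha>0$ allows the curvature to blow up in finite time. For arbitrary $f$ we find the sharp bound on the initial slope that prevents this, and we construct a limit flow which is eventually smooth and becomes round. The main tool is a maximum principle comparing a hypersurface with its dilates. As an application, we prove the global curvature estimate for star-shaped $k$-convex solutions of $\sigma_k(\ka)=\psi(X,\nu)$ for all $k$ and $n$.
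\end{abstract}

\maketitle

\section{Introduction}

The motion of closed hypersurfaces by homogeneous functions of the principal curvatures is a classical subject. For expanding flows the basic theorem is due to Gerhardt \cite{G90} and Urbas \cite{U90}: a star-shaped hypersurface moving with speed $1/f$, where $f$ is a concave curvature function, exists for all time and becomes round. Speeds $f^{-\beta}$ were treated in \cite{G14}.

Speeds which also involve the support function $u=\ip X\nu$ and the distance $\rho=|X|$ arise in Minkowski type problems, see \cite{Iv,SY,BIS}. For star-shaped hypersurfaces, Ding and Li \cite{DL1} proved convergence to a sphere for the speed $u^\alpha f^{-\beta}$ when $\alpha\le0<\beta\le1-\alpha$. In \cite{DL2} they extended this to $u^\alpha\rho^\delta f^{-\beta}$ with $\alpha\le0<\beta\le1-\alpha-\delta$. The condition $\alpha+\beta+\delta\le1$ is necessary for existence for all time, since otherwise spheres reach infinity in finite time. The condition $\alpha\le0$ is used only in the curvature estimate. It was dropped in \cite{DL2} for convex hypersurfaces moving by powers of the Gauss curvature, and related estimates for convex hypersurfaces and inverse concave $f$ are in \cite{BIS}. Our purpose is to find out when this condition is really needed.

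Let $n\ge2$ and $\beta>0$, and let $\nu$ be the outer unit normal. We consider
\begin{equation}\label{flow}
\frac{\p X}{\p t}=u^\alpha\rho^\delta f^{-\beta}(\ka)\,\nu,\qquad X(\cdot,0)=X_0 .
\end{equation}
The class of curvature functions is that of \cite{DL1}, taken smooth and normalized.

\begin{assumption}\label{ass}
$\Gamma\subset\R^n$ is an open convex symmetric cone containing the positive cone $\Gamma_+$. The function $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric, concave and homogeneous of degree one. It satisfies $f>0$ and $\p f/\p\ka_i>0$ in $\Gamma$, $f=0$ on $\p\Gamma$, and $f(1,\dots,1)=1$.
\end{assumption}

This assumption is in force throughout. A hypersurface is called \emph{admissible} if it is a smooth radial graph over $\Sn$ with $\ka\in\Gamma$ everywhere. The answer depends on how $f$ grows in a single variable. We use two mutually exclusive conditions:
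\begin{gather}
|\ka|\,\frac{\p f}{\p\ka_i}\ge c_0f\quad\text{in }\Gamma,\text{ for all $i$ and some }c_0>0;\tag{G}\label{G}\\
\sup_{R>0}f(R,1,\dots,1)<\infty.\tag{B}\label{B}
\end{gather}
Put $m=1-\alpha-\beta-\delta$. Let $\varphi(t)=e^t$ if $m=0$, and $\varphi(t)=(1+mt)^{1/m}$ if $m>0$. Our main result is the following.

\begin{theorem}\label{t1}
Suppose that $f$ satisfies \eqref{G}, $\beta>0$ and $\alpha+\beta+\delta\le1$. For every admissible $M_0$, the flow \eqref{flow} has a unique smooth admissible solution $M_t$ for all $t\ge0$. The hypersurfaces $\varphi(t)^{-1}M_t$ converge in $C^\infty$ to a sphere centered at the origin, exponentially in the time $\log\varphi(t)$.
\end{theorem}

The next theorem shows that some hypothesis on $f$ is needed. It also gives the exact slope up to which none is needed. Part (i) contains the main theorem of \cite{DL1}.

\begin{theorem}\label{t2}
Let $\delta=0$ and $0<\beta\le1-\alpha$, and let $\rho_0$ denote the radial function of $M_0$.

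(i) For every $f$, the conclusion of Theorem \ref{t1} holds for all admissible $M_0$ with $\alpha|D\log\rho_0|^2\le1+\beta$ on $\Sn$.

(ii) Suppose that $f$ satisfies \eqref{B}, $\alpha>0$, $L>0$ and $\alpha L^2>1+\beta$. Then there is a smooth, uniformly convex $M_0$ enclosing the origin, with $|D\log\rho_0|\le L$, for which the curvature of $M_t$ blows up in finite time.
\end{theorem}

These singularities are confined to a bounded time interval. Let $H=\sum_i\ka_i$ and $f_\eps=f^{1-\eps}(H/n)^\eps$ for $0<\eps\le\frac12$. Each $f_\eps$ satisfies Assumption \ref{ass} and \eqref{G}.

\begin{theorem}\label{t3}
Let $\delta=0$ and $0<\beta\le1-\alpha$, let $f$ be arbitrary, and let $M_0$ be admissible. As $\eps\downarrow0$, the radial functions of the flows \eqref{flow} defined by $f_\eps$ increase to a locally Lipschitz function on $\Sn\times[0,\infty)$. This limit agrees with the smooth solution for $f$ as long as the latter exists. After a finite time it is a smooth admissible solution of \eqref{flow}, and it converges as in Theorem \ref{t1}.
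\end{theorem}

We now give examples, omitting normalizing constants. Let $\sigma_k$ be the $k$th elementary symmetric function and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Since $\sigma_k/\sigma_1$ is nondecreasing in each variable on $\Gamma_k$, we have $\p_i\log\sigma_k\ge1/H$. Hence $\sigma_k^{1/k}$ satisfies \eqref{G}. The quotients $(\sigma_l/\sigma_k)^{1/(l-k)}$ on $\Gamma_l$, $1\le k<l$, and the means $(\sum\ka_i^{-r})^{-1/r}$ on $\Gamma_+$, $r>0$, satisfy \eqref{B}. A weighted geometric mean satisfies \eqref{G} if one factor does, and \eqref{B} if all factors do. So for the standard examples the range of exponents is completely determined.

\begin{corollary}\label{cor}
Let $\delta=0$, $\beta>0$ and $f=\prod f_j^{a_j}$, where $a_j>0$, $\sum a_j=1$ and each $f_j$ is one of the functions just listed. The conclusion of Theorem \ref{t1} holds for all admissible $M_0$ if and only if

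(i) $\alpha+\beta\le1$, when some $f_j$ is of the form $\sigma_k^{1/k}$;

(ii) $\alpha+\beta\le1$ and $\alpha\le0$, otherwise.
\end{corollary}

Remark: Some functions satisfy neither \eqref{G} nor \eqref{B}, for instance those growing logarithmically in the largest curvature. Theorems \ref{t2}(i) and \ref{t3} apply to them, but we do not decide whether singularities can occur.

Our estimates also apply to the prescribed curvature equation.

\begin{theorem}\label{t4}
Suppose that $f$ satisfies \eqref{G}. Let $M$ be an admissible solution of $f(\ka)=\psi(X,\nu)$, where $\psi$ is positive and $C^2$ near the unit normal bundle of $M$. Then $\max_M|\ka|\le C$, where $C$ depends only on $n$, $f$, $\min u$, $\max\rho$, $\inf\psi$ and $\|\psi\|_{C^2}$.
\end{theorem}

For $f=\sigma_k^{1/k}$ this answers a question of Guan, Li and Li \cite[Remark 3.5]{GLL}. The estimate was known for $k=2$ and for convex solutions \cite{GRW}, for $k=n-1,n-2$ \cite{RW1,RW2}, and recently for $2k\ge n$ by Yan \cite{Yan}; see also Yang \cite{Yang}. Ren, Wang and Yin \cite{RWY} proved the analogue for $\sigma_k(D^2w)$ on Euclidean domains for all $k$, using the divergence structure of $\sigma_k$. To our knowledge the range $3\le k<n/2$ was open for hypersurfaces. For curvature quotients the estimate is false \cite{GRW}.

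The new ingredient is Lemma \ref{key}, which leads to a modulus of continuity for $\nu$. We consider balls inside $M$ which are tangent to the dilate $(1-s)M$, and apply the maximum principle in the two contact points and in $s$. The computation in the two points follows the noncollapsing arguments of Andrews \cite{A}, Andrews, Langford and McCoy \cite{ALM} and Brendle \cite{Br}. The gain from a nearly degenerate direction is in the spirit of Ishii and Lions \cite{IL}. Once $\nu$ is equicontinuous, the curvature is bounded by a variant of the arguments in \cite{SUW,DL1}. A similar order of steps, one derivative lower, appears in \cite{HZZ}. Theorem \ref{t2}(i) comes from keeping a term that is discarded in \cite{DL1}. Loss of smoothness for other flows was shown in \cite{AMZ,Iv}.

We shall work with the normalized flow. Replacing $X$ by $\varphi^{-1}X$ and taking $\log\varphi$ as the new time, again called $t$, we turn \eqref{flow} into
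\begin{equation}\label{nflow}
\p_tX=S\nu-X,\qquad S=u^\alpha\rho^\delta f^{-\beta}.
\end{equation}

Section 2 collects notation and formulas, and Section 3 contains the a priori estimates. The convergence results are proved in Section 4 and the singular examples are constructed in Section 5. Theorem \ref{t4} is proved in Section 6.

\section{Preliminary}

\subsection{Curvature functions}
For a symmetric matrix $A$ we write $A\in\Gamma$ if its eigenvalues lie in $\Gamma$, and $F(A)$ for the value of $f$ on them. The function $F$ is concave and monotone, and $F^{ij}=\p F/\p A_{ij}$ is diagonal when $A$ is. By concavity and homogeneity,
\begin{equation}\label{conc}
F^{ij}(A)A_{ij}=F(A),\qquad F^{ij}(A)B_{ij}\ge F(B)\quad(A\in\Gamma,\ B\in\overline\Gamma).
\end{equation}
In particular $\sum F^{ii}\ge1$ and $0<F\le H/n$ in $\Gamma$. Averaging over conjugations by diagonal sign matrices gives $f(B_{11},\dots,B_{nn})\ge F(B)$. If $A$ is diagonal with entries $\ka_1\ge\dots\ge\ka_n$, then $|\ka_i|\le n\ka_1$, $F^{11}\le\dots\le F^{nn}$, and
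\begin{equation}\label{second}
F^{ij,kl}\xi_{ij}\xi_{kl}\le-2\sum_{\ka_i<\ka_1}\frac{F^{ii}-F^{11}}{\ka_1-\ka_i}\,\xi_{1i}^2
\end{equation}
for symmetric $\xi$; see \cite[Section 2.1]{G06}. Integrating \eqref{G} in the $i$th variable gives
\begin{equation}\label{growth}
f(\ka+\tau e_i)\ge(1+\tau/|\ka|)^{c_0}f(\ka)\qquad(\ka\in\Gamma,\ \tau\ge0).
\end{equation}

\begin{lemma}\label{cone}
If $B\in\overline\Gamma$ and $\ip{B\zeta}\zeta<0$, then $F(B+c\,B\zeta\otimes B\zeta)>0$ for every $c>0$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ be the ordered eigenvalues of $B$ and of $B'=B+cB\zeta\otimes B\zeta$. Then $\mu_i'\ge\mu_i$ for all $i$. Let $V_-$ be the sum of the negative eigenspaces of $B$. The vector $B\zeta$ has a nonzero component in $V_-$. For every subspace $V$ with $\dim V=\dim V_-$,
\[
\operatorname{tr}_VB'\ge\operatorname{tr}_VB\ge\operatorname{tr}_{V_-}B .
\]
The first inequality is strict if $V=V_-$, and the second is strict otherwise. Minimizing over $V$, we find $j$ with $\mu_j<0$ and $\mu_j'>\mu_j$.

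Suppose $\mu'\in\p\Gamma$. Choose $a\ne0$ with $a\cdot\mu'=0$ and $a\cdot\ka\ge0$ on $\overline\Gamma$. All $a_i$ are nonnegative, since $\Gamma_+\subset\Gamma$. Thus $a\cdot\mu=0$ and $a_j=0$, and there is $i$ with $a_i>0$ and $\mu_i\ge0$. Interchanging $\mu_i$ and $\mu_j$ gives a point of $\overline\Gamma$ whose product with $a$ is $a_i(\mu_j-\mu_i)<0$. This is a contradiction.
\end{proof}

\subsection{Radial graphs}
Let $D$ be the connection of the round metric $e$ on $\Sn$, and let $\nabla$ be that of $M$. Write $h_{ij}$ for the second fundamental form and $A$ for the Weingarten map. With $\gamma=\log\rho$ and $\omega=\sqrt{1+|D\gamma|^2}$ we have $u=\rho/\omega$ and $|X^\top|=u|D\gamma|$. The flow \eqref{nflow} is equivalent to the parabolic equation
\begin{equation}\label{scalar}
\p_t\gamma=Q-1,\qquad Q=\frac Su=e^{-m\gamma}\omega^{1+\beta-\alpha}F^{-\beta}\Big(\delta^i_j-\big(e^{ik}-\tfrac{\gamma^i\gamma^k}{\omega^2}\big)\gamma_{kj}\Big);
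\end{equation}
see \cite[Section 2]{DL1}. The right side is convex in $D^2\gamma$. Since $m\ge0$, it is nonincreasing in $\gamma$, so smooth admissible sub- and supersolutions obey the comparison principle. In an orthonormal frame on $M$,
\begin{equation}\label{ident}
\begin{gathered}
\nabla u=AX^\top,\qquad u_{;ij}=\ip X{\nabla h_{ij}}+h_{ij}-u(h^2)_{ij},\qquad (\tfrac12\rho^2)_{;ij}=\delta_{ij}-uh_{ij},\\
h_{ii;11}=h_{11;ii}+\ka_1\ka_i^2-\ka_1^2\ka_i\quad\text{if $h$ is diagonal.}
\end{gathered}
\end{equation}

\subsection{Evolution equations}
Along \eqref{nflow} we have
\begin{equation}\label{evol}
\begin{gathered}
\p_t\nu=-\nabla S,\qquad\p_tu=S-u-\ip X{\nabla S},\\
\p_th^i_j=-\nabla^i\nabla_jS-S(h^2)^i_j+h^i_j .
\end{gathered}
\end{equation}
Define
\[
a^{ij}=\frac{\beta S}FF^{ij},\qquad\cT=\sum_ia^{ii}\ge\frac{\beta S}F,\qquad\cL=\p_t-a^{ij}\nabla_i\nabla_j+\alpha Q\ip X{\nabla\,\cdot\,}.
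\]
Since $a^{ij}h_{ij}=\beta S$, formulas \eqref{ident} and \eqref{evol} give, in a principal frame,
\begin{align}
\cL u&=u\,a^{ii}\ka_i^2+(1-\beta)S-u-\delta S|X^\top|^2/\rho^2,\label{Lu}\\
\cL(\tfrac12\rho^2)&=(1+\beta)Su+\alpha Q|X^\top|^2-\rho^2-\cT.\label{Lrho}
\end{align}

\section{A Priori Estimates}

In this section $\beta>0$, $m\ge0$, and $M_t$ is the admissible solution of \eqref{nflow} on its maximal interval $[0,T)$. The first lemma is contained in \cite{DL1,DL2}. We include a short proof.

\begin{lemma}\label{low}
The quantity $\max_{\Sn}|D\gamma|$ is nonincreasing, and
\begin{equation}\label{bounds}
C_0^{-1}\le u\le\rho\le C_0,\qquad C_0^{-1}\le F\le C_0 .
\end{equation}
Here $C_0$ depends only on the exponents and on the corresponding bounds for $M_0$.
\end{lemma}

\begin{proof}
At a spatial maximum of $\gamma$ we have $\p_t\gamma\le e^{-m\gamma}-1$, and at a minimum the reverse inequality holds. So $|\gamma|\le\max|\gamma(\cdot,0)|$.

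The linearization of \eqref{scalar} is $\p_t\phi=\mathcal P\phi-mQ\phi$, where $\mathcal P$ is elliptic and has no zeroth order term. It is solved by $\phi=Q-1$, so $\p_tQ=\mathcal PQ-mQ(Q-1)$. Hence $Q$ stays between $\min\{1,\min Q(\cdot,0)\}$ and $\max\{1,\max Q(\cdot,0)\}$.

By rotation invariance the linearization is also solved by $\phi=V\gamma$, where $V(z)=\ip zab-\ip zba$ with $a,b$ orthonormal. Thus $\max|V\gamma|$ is nonincreasing, and so is $\max|D\gamma|=\sup_V\max|V\gamma|$. The bounds for $u$ and $F$ follow.
\end{proof}

Next we show that the slope becomes small in a time which does not depend on the ellipticity of $f$.

\begin{lemma}\label{decay}
Let $\delta=0$. There is $t_1=t_1(n,\alpha,\beta,C_0)$ such that $\alpha|D\gamma|^2\le1$ for $t_1\le t<T$.
\end{lemma}

\begin{proof}
Let $\Theta=\log(\rho/u)+b\rho^N$ and $\tau=bN\rho^N$, where $b,N>0$ and $N\tau\le1$. Write $u/\rho=\cos\vartheta$ and
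\[
I=a^{ij}(\log\rho)_i(\log\rho)_j\le\cT\rho^{-2}\sin^2\vartheta .
\]
At a spatial maximum of $\Theta$ we have $\nabla\log u=(1+\tau)\nabla\log\rho$. There \eqref{Lu}, \eqref{Lrho} and $\sum a^{ii}(\ka_i-u/\rho^2)^2\ge0$ give
\begin{align*}
\cL\log\rho&=Q\big((1+\beta)\cos^2\vartheta+\alpha\sin^2\vartheta\big)-1-\cT\rho^{-2}+2I,\\
\cL\log u&\ge Q(2\beta\cos^2\vartheta+1-\beta)-1-\cT\rho^{-2}\cos^2\vartheta+(1+\tau)^2I .
\end{align*}
Therefore, with $C=C(\alpha,\beta,C_0)$,
\begin{align*}
\cL\Theta&=(1+\tau)\cL\log\rho-N\tau I-\cL\log u\\
&\le-(mQ+\cT\rho^{-2})\sin^2\vartheta+(1-N\tau)I+C\tau
\le\tau\big(C-N\cT\rho^{-2}\sin^2\vartheta\big).
\end{align*}
Fix $\eps>0$. Choose $N$ so large that the last bracket is at most $-1$ wherever $\log(\rho/u)\ge\eps$. Then choose $b$ so small that $N\tau\le1$ and $b\rho^N\le\eps$. While $\max\Theta\ge2\eps$, it decreases at a rate at least $bNC_0^{-N}$. So $\log\omega\le2\eps$ after a controlled time. A small $\eps$ gives the lemma.
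\end{proof}

We come to the main estimate. Let $M$ be any admissible hypersurface satisfying \eqref{bounds}. For $\eps\in(0,1]$, $\theta\in(0,\frac12)$ and $K>0$ put
\[
q(s)=\frac{\eps+Ks^\theta}s,\qquad0<s\le\tfrac12 .
\]
Let $x,y\in M$ have position vectors $X,Y$. Unless stated otherwise, geometric quantities are evaluated at $x$. Set
\begin{gather}
\ell=1-s,\quad W=Y-\ell X,\quad d=|W|,\quad\lambda=qu,\quad b=\tfrac12qd^2,\quad v=W+bX,\notag\\
Z(x,y,s)=-\ip W\nu-\tfrac12\lambda d^2=-\ip v\nu.\label{Z}
\end{gather}
Thus $Z\le0$ means that $Y$ lies outside the open ball of radius $1/\lambda$ which has outer normal $\nu$ at $\ell X$. We record two elementary facts.

(Z1) The function $z\mapsto|z|/\rho(z/|z|)$ is homogeneous of degree one and has gradient $\nu/u$ on $M$, so it is $C_0$-Lipschitz. It equals $1$ at $Y$ and $\ell$ at $\ell X$. Hence $d\ge s/C_0$. At a point where $Z\ge0$ we have $\lambda d\le2$, and consequently
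\[
Ks^\theta\le2C_0^2,\qquad b+|v|\le C(C_0).
\]

(Z2) Since $M$ is smooth and embedded, $\ip{X-Y}\nu\le C_M|X-Y|^2$ for some $C_M$. Also $|X-Y|\le(1+C_0^2)d$ and $-\ip W\nu=\ip{X-Y}\nu-su$. So $Z<0$ wherever $q(s)$ exceeds a constant depending only on $C_M$ and $C_0$. Note that $q(s)\ge\max\{K,\eps/s\}$.

\begin{lemma}\label{key}
Suppose that $f$ satisfies \eqref{G}. Given $C_0$, $\eps$ and $\Lambda$, there is $\theta\in(0,\frac12)$ with the following property. Let $M$ be admissible and satisfy \eqref{bounds}, let $K>0$, and suppose that $Z$ has a local maximum equal to zero at $(x,y,s)$ with $s\le\theta$. Then
\[
v\in T_xM,\qquad|Av|\le2,\qquad\nabla_vF>\Lambda .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: first derivatives.} Put
\[
P=\nu+\lambda W,\qquad J=-q'/q>0,\qquad\zeta=JW-X,\qquad w=W/d,
\]
and let $\cR$ be the reflection in $w^\perp$. The equation $Z=0$ gives $v\in T_xM$, $P=\cR\nu$ and $\ip WP=\frac12\lambda d^2$. The derivative of $Z$ in $y$ is $-\ip P\cdot$, so $P$ is normal to $M$ at $y$. Moreover
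\[
0=Z_s=-\ip XP-\tfrac12q'ud^2=\ip\zeta P .
\]
Hence $\zeta\in T_yM$ and $\ip XP>0$. It follows that $\ip YP>0$, so $P$ is the outer unit normal at $y$.

Take normal coordinates $x_i$ at $x$ along principal directions $e_i$, and normal coordinates $y_i$ at $y$ along $\eta_i=\cR e_i$. Let $B$ be the second fundamental form at $y$ in the frame $\eta_i$. Write
\[
W_i=\ip W{e_i},\qquad w_i=W_i/d,\qquad\zeta_i=\ip\zeta{\eta_i},\qquad p_i=\ell\lambda-\ka_i .
\]
We have
\begin{equation}\label{Zx}
Z_{x_i}=\ell\ip{\p_iX}P-\ip W{\p_i\nu}-\tfrac12qd^2\,\p_iu ,
\end{equation}
and this vanishes at the maximum. Thus $bu_i=p_iW_i$, or equivalently
\begin{equation}\label{Av}
\ka_i\ip v{e_i}=\ell\lambda W_i .
\end{equation}
In particular $|Av|\le\lambda d\le2$. The vectors $-\cR\zeta$ and $v/b$ both lie in $T_xM$ and in the line $X+\R W$. As $W\notin T_xM$, they are equal. So \eqref{Av} gives
\begin{equation}\label{kz}
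\ka_i\zeta_i=-\ell\lambda W_i/b .
\end{equation}

\emph{Step 2: second derivatives.} At the maximum point,
\[
\p_{x_i}P=\ka_ie_i+qu_iW-\ell\lambda e_i=-p_i\eta_i,\qquad\p_{y_i}P=\lambda\eta_i,\qquad\p_sP=-\lambda\zeta .
\]
We differentiate $Z_{y_i}$, $Z_s$ and \eqref{Zx} once more. Using the Codazzi equation, $\ip v\nu=0$, $\ip{e_i}{\eta_i}=1-2w_i^2$ and $\ip W{\eta_i}=-W_i$, we find
\begin{gather*}
Z_{y_iy_j}=B_{ij}-\lambda\delta_{ij},\qquad Z_{x_iy_j}=p_i\delta_{ij},\qquad Z_{sy_i}=\lambda\zeta_i,\\
Z_{sx_i}=-p_i\zeta_i-(1+J\ell)\lambda W_i,\qquad Z_{ss}=-\lambda|\zeta|^2+\lambda r,\\
Z_{x_ix_i}=-\nabla_vh_{ii}-c_1\ka_i+\ell^2\lambda+2\ell p_i(2w_i^2-1),
\end{gather*}
where
\[
r=d^2\Big(J^2-\frac{q''}{2q}\Big),\qquad c_1=\ell\ip\nu P+b .
\]
The bilinear form $[\cdot,\cdot]=-D^2Z$ is positive semidefinite. Let $\|\cdot\|$ be its seminorm, and put
\[
E_i^\pm=\p_{x_i}\pm\ell\,\p_{y_i},\qquad E_0=\p_s+\sum_i\zeta_i\p_{y_i}.
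\]
Then $\|E_i^\pm\|^2=\nabla_vh_{ii}+c_1\ka_i-\ell^2B_{ii}-2\ell p_i(2w_i^2-1\pm1)$. A convex combination of these two identities eliminates $p_i$:
\begin{equation}\label{main}
\nabla_vh_{ii}+c_1\ka_i=\ell^2B_{ii}+(1-w_i^2)\|E_i^+\|^2+w_i^2\|E_i^-\|^2 .
\end{equation}
We also obtain, using \eqref{kz} for the last identity,
\begin{gather}
\|E_0\|^2=-\ip{B\zeta}\zeta-\lambda r,\qquad[\p_{x_i},E_0]=(1+J\ell)\lambda W_i,\label{E0}\\
[E_i^+,E_0]=(1+J\ell)\lambda W_i-\ell(B\zeta)_i,\qquad[E_i^+,\p_s]=\Big(1+J\ell+\frac\ell b\Big)\lambda W_i.\label{mixed}
\end{gather}

\emph{Step 3: sizes.} Suppose that the lemma fails. Then there is a sequence of such configurations with $s\le\theta\to0$ and $\nabla_vF\le\Lambda$. We suppress its index. Below, $c$ and $C$ are positive constants independent of that index.

By (Z1) and $\lambda\ge\eps/(C_0s)$, the numbers $s$, $d$ and $1/\lambda$ are comparable. In particular $\lambda\to\infty$. Both $s^2J^2$ and $s^2q''/(2q)$ lie in $[1-2\theta,1]$. Hence
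\[
c\le Jd\le C,\qquad|\zeta|+|c_1|\le C,\qquad r\to0 .
\]
Since $B\le\lambda\,\mathrm{Id}$ and $\operatorname{tr}B>0$, we have $|B|\le C\lambda$. So $\|\p_{y_i}\|$, $\|\p_s\|$ and $\|E_0\|$ are at most $C\sqrt\lambda$. Finally, because $\ip X{\nu+P}\ge u$,
\begin{equation}\label{angle}
1-w_i^2\ge\ip w\nu^2=\tfrac14\lambda^2d^2\ge c,\qquad\sum_iw_i^2=\tfrac14|\nu+P|^2\ge c .
\end{equation}
Multiply \eqref{main} by $F^{ii}$ and sum over $i$. Since $\nabla_vF+c_1F\le C$, we get
\begin{equation}\label{sum}
\sum_iF^{ii}\big(B_{ii}+c\|E_i^+\|^2\big)\le C .
\end{equation}

\emph{Step 4: the direction $E_0$ is almost null.} By \eqref{mixed} and the Cauchy--Schwarz inequality,
\[
\ell|(B\zeta)_i|\le|[E_i^+,E_0]|+|[E_i^+,\p_s]|\le C\sqrt\lambda\,\|E_i^+\| .
\]
The matrix $F^{ij}$ is diagonal, so \eqref{sum} and \eqref{conc} yield
\[
F\big(B+c\lambda^{-1}B\zeta\otimes B\zeta\big)\le C .
\]
Along a subsequence, $B/\lambda\to B_\infty\in\overline\Gamma$ and $(\zeta_i)\to\zeta_\infty$. Dividing by $\lambda$, we get $F(B_\infty+cB_\infty\zeta_\infty\otimes B_\infty\zeta_\infty)=0$. Lemma \ref{cone} implies $\ip{B_\infty\zeta_\infty}{\zeta_\infty}\ge0$. By \eqref{E0}, this means that $\|E_0\|^2/\lambda\to0$.

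\emph{Step 5: conclusion.} By \eqref{angle} we may assume that $|w_i|\ge c$ for one fixed $i$. Then \eqref{E0} gives
\[
c\lambda\le|[\p_{x_i},E_0]|\le\|\p_{x_i}\|\,\|E_0\| .
\]
So $\|\p_{x_i}\|^2/\lambda\to\infty$. As $\|\p_{y_i}\|\le C\sqrt\lambda$, also $\|E_i^+\|^2/\lambda\to\infty$. The vector $\mu=(B_{11},\dots,B_{nn})$ satisfies $|\mu|\le C\lambda$ and $f(\mu)\ge F(B)\ge1/C_0$. By \eqref{conc} and \eqref{growth}, the left side of \eqref{sum} is at least
\[
f\big(\mu+c\|E_i^+\|^2e_i\big)\ge C_0^{-1}\Big(1+\frac{c\|E_i^+\|^2}{C\lambda}\Big)^{c_0}\longrightarrow\infty .
\]
This contradicts \eqref{sum}.
\end{proof}

\begin{lemma}\label{Zflow}
Suppose that $f$ satisfies \eqref{G}. For every $\eps\in(0,1]$ there are $\theta$ and $K$ such that $Z\le0$ on $M_t\times M_t\times(0,\frac12]$ for all $t\in[0,T)$.
\end{lemma}

\begin{proof}
At a point where $Z=0$ and $|Av|\le2$, formula \eqref{evol} and (Z1) give
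\begin{align*}
\p_tZ&=-\ip{\p_tW}{\nu+\lambda W}-b(S-u)+\nabla_vS\\
&\le C+S\Big(\alpha\frac{\ip X{Av}}u+\delta\frac{\ip Xv}{\rho^2}-\beta\frac{\nabla_vF}F\Big).
\end{align*}
So there is $\Lambda$, depending only on $C_0$ and the exponents, such that $\nabla_vF>\Lambda$ implies $\p_tZ<0$ at such a point. Take $\theta$ from Lemma \ref{key}. Using (Z2), choose $K>2C_0^2\theta^{-\theta}$ so large that $Z<0$ at $t=0$.

By (Z1), $Z<0$ for $s\ge\theta$ at all times. By (Z2), $Z<0$ for small $s$, uniformly on compact time intervals. If the claim fails, there is therefore a first time at which $Z$ vanishes at some $(x,y,s)$, and $0<s<\theta$. There $\p_tZ\ge0$, whereas Lemma \ref{key} gives $\p_tZ<0$.
\end{proof}

\begin{lemma}\label{equi}
Consider a family of admissible hypersurfaces satisfying \eqref{bounds}. Suppose that for each $\eps\in(0,1]$ there are $\theta,K$ such that $Z\le0$ for all members. Then the gradients $D\gamma$ are equicontinuous on $\Sn$.
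\end{lemma}

\begin{proof}
If $Ks^\theta\le\eps$, the inequality $Z\le0$ gives $\ip{X-Y}\nu\le C(s+\eps|X-Y|^2/s)$ with $C=C(C_0)$. Taking $s=\sqrt\eps\,|X-Y|$, we find $r_\eps>0$ such that
\begin{equation}\label{oneside}
\ip{X-Y}{\nu(X)}\le C\sqrt\eps\,|X-Y|\qquad\text{whenever }|X-Y|\le r_\eps .
\end{equation}

It suffices to prove that the normals are equicontinuous. If they are not, there are points $X_j,Y_j$ on members $M_j$ with $d_j=|X_j-Y_j|\to0$ and $|\nu(X_j)-\nu(Y_j)|\ge c>0$. Rotate so that $X_j$ points upward. By \eqref{bounds}, near the origin $d_j^{-1}(M_j-X_j)$ is the graph of a function $g_j$ with $g_j(0)=0$ and $|Dg_j|\le C$, over balls which exhaust $\R^n$. Pass to a subsequence along which $g_j\to g$ locally uniformly, and along which the two marked points and their tangent planes converge.

Since $H>0$,
\[
\Big(\delta_{ab}-\frac{\p_ag_j\,\p_bg_j}{1+|Dg_j|^2}\Big)\p_{ab}g_j\le0 ,
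\]
and these operators are uniformly elliptic. Hence $g$ is a viscosity supersolution of Pucci's minimal equation. By \eqref{oneside}, the graph of $g$ lies above both limit planes, and it touches each of them. A nonnegative supersolution which vanishes at a point vanishes identically \cite[Proposition 4.9]{CC}. So both planes coincide with the graph of $g$, although their normals differ. This is a contradiction.
\end{proof}

We can now bound the largest principal curvature $\ka_1$.

\begin{lemma}\label{curv}
(i) If $f$ satisfies \eqref{G}, then $\ka_1$ is bounded on $[0,T)$.

(ii) If $\delta=0$ and $\alpha|D\gamma|^2\le1+\beta$ at $t=0$, then $\ka_1\le Ce^{Ct}$.

(iii) If $\delta=0$, then $\ka_1\le C(n,\alpha,\beta,C_0)$ for $t_1+1\le t<T$.
\end{lemma}

\begin{proof}
At a maximum point of a test function we use a principal frame. As usual we may replace $\ka_1$ by $h^1_1$ there; see \cite[proof of Lemma 3.7]{DL1}. We may assume $\ka_1\ge1$.

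Put $\xi=u_{;1}/u=\ka_1\ip X{e_1}/u$ and $\eta=F_{;1}/F$. Expanding $S_{;11}/S=(\log S)_{;11}+(\log S)_{;1}^2$ in \eqref{evol} and using \eqref{ident}, we obtain
\begin{align*}
\cL h^1_1={}&\ka_1a^{ii}\ka_i^2+\frac{\beta S}FF^{ij,kl}h_{ij;1}h_{kl;1}-(1+\beta-\alpha)S\ka_1^2\\
&+S\Big(\alpha\xi^2-\beta\eta^2-\big(\alpha\xi+\delta\rho_{;1}/\rho-\beta\eta\big)^2\Big)+O(\ka_1).
\end{align*}
For real $z$ we have $\beta\eta^2+(z-\beta\eta)^2\ge z^2/(1+\beta)$. Together with \eqref{second}, this gives
\begin{equation}\label{Lh}
\cL h^1_1\le\ka_1a^{ii}\ka_i^2-2\sum_{\ka_i<\ka_1}\frac{a^{ii}-a^{11}}{\ka_1-\ka_i}h_{11;i}^2+\mu S\ka_1^2+C\ka_1 .
\end{equation}
Here $C$ depends only on $n$, $C_0$ and the exponents, and
\[
\mu=(1+\beta-\alpha)\Big(\frac\alpha{1+\beta}\,\frac{\ip X{e_1}^2}{u^2}-1\Big).
\]

We first prove (ii) and (iii). In these cases $1+\beta-\alpha\ge2\beta>0$. At a spatial maximum of $\Theta=\log(\ka_1/u)$ the gradient terms cancel, so \eqref{Lu} and \eqref{Lh} give
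\[
\cL\Theta\le\mu S\ka_1+C .
\]
Recall that $|\ip X{e_1}|\le u|D\gamma|$. In case (ii), Lemma \ref{low} gives $\mu\le0$, and the claim follows. In case (iii), Lemma \ref{decay} gives $\mu\le-2\beta^2/(1+\beta)$ for $t\ge t_1$. At a space-time maximum of $\Theta+\log\frac{t-t_1}{1+t-t_1}$ we then have $\ka_1\le C+C/(t-t_1)$, which proves (iii).

For (i), fix a small $\eps>0$. Mollify $\gamma(\cdot,t)$ by convolution on $SO(n+1)$. By Lemmas \ref{Zflow} and \ref{equi}, the mollifications converge to $\gamma$ in $C^1(\Sn)$, uniformly in $t$. Hence one of them, $\bar\gamma$, has a support function $\bar u=e^{\bar\gamma}(1+|D\bar\gamma|^2)^{-1/2}$ with $|u-\bar u|\le\eps$. Put $\tilde u=\bar u-2\eps$ and $\chi=u-\tilde u$. Then
\[
\eps\le\chi\le3\eps,\qquad\tilde u\ge1/(2C_0).
\]
Regard $\tilde u$ as a function of $(X/|X|,t)$. Since $\gamma$ and $\p_t\gamma$ are bounded, so are $\p_t\tilde u$, $D\tilde u$ and $D^2\tilde u$. As $a^{ij}h_{ij}=\beta S$ and $\cT\ge c$, we get $|\cL\tilde u|\le C_1\cT$, with $C_1$ depending on $\eps$.

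Let $N=C_1/\eps$ and
\[
\Theta=\log\ka_1-\log\chi+\tfrac N2\rho^2 .
\]
Consider a maximum of $\Theta$ over $[0,T']$, $T'<T$, attained at a positive time. Below, $C'$ may depend on $\eps$, while $c$ and $C$ do not. Put $z_i=h_{11;i}/\ka_1$ and $\pi_i=\chi_{;i}/\chi$. By \eqref{Lu}, \eqref{Lrho}, \eqref{Lh} and the choice of $N$,
\begin{equation}\label{max}
0\le-\frac{\tilde u}\chi\sum_ia^{ii}\ka_i^2+C\ka_1+C'+\sum_ia^{ii}(z_i^2-\pi_i^2)-\sum_{|\ka_i|<\ka_1/2}(a^{ii}-a^{11})z_i^2 .
\end{equation}
The critical point equation is $z_i=\pi_i-N\ip X{e_i}$, and $|\pi_i|\le C'\ka_1$. Hence $|z_i^2-\pi_i^2|\le C'\ka_1$. An index with $|\ka_i|\ge\ka_1/2$ contributes at most $C'a^{ii}\ka_i^2/\ka_1$ to the last two sums in \eqref{max}. Any other index contributes
\[
a^{11}z_i^2-a^{ii}\pi_i^2\le a^{11}(z_i^2-\pi_i^2)\le C'a^{11}\ka_1 .
\]
Therefore
\[
\Big(\frac1{6C_0\eps}-\frac{C'}{\ka_1}\Big)\sum_ia^{ii}\ka_i^2\le C\ka_1+C' .
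\]
By \eqref{G}, $\sum a^{ii}\ka_i^2\ge a^{11}\ka_1^2\ge c\ka_1$. We choose $\eps$ so that $c/(12C_0\eps)\ge C+1$. Then $\ka_1$ is bounded at the maximum point, independently of $T'$. This proves (i).
\end{proof}

\section{Proof Of Theorems \ref{t1}, \ref{t2}(i) and \ref{t3}}

Suppose that $\ka_1$ is bounded on some time interval. By \eqref{bounds}, $\ka$ then stays in a compact subset of $\Gamma$. So \eqref{scalar} is uniformly parabolic and convex in $D^2\gamma$, and $\gamma$ is bounded in $C^2$. Krylov's interior H\"older estimate for second derivatives \cite{Kr} and the Schauder estimates bound all derivatives of $\gamma$. In particular, $T<\infty$ is possible only if $\ka_1$ is unbounded as $t\to T$. Uniqueness follows from the comparison principle.

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}(i)]
For Theorem \ref{t1} we use Lemma \ref{curv}(i). For Theorem \ref{t2}(i) we use Lemma \ref{curv}(ii) and then (iii). In both cases $T=\infty$, the equation is uniformly parabolic on $[0,\infty)$, and all derivatives of $\gamma$ are uniformly bounded.

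Consider the solutions $V\gamma$ of the linearized equation from Lemma \ref{low}. If $m>0$, they decay exponentially by the maximum principle. If $m=0$, the parabolic Harnack inequality reduces their oscillation by a fixed factor in each unit of time. They have mean zero on $\Sn$, so again they decay exponentially. Thus $|D\gamma|\le Ce^{-ct}$, and by interpolation all higher spatial derivatives decay exponentially. Now \eqref{scalar} reads $\p_t\gamma=e^{-m\gamma}-1+O(e^{-ct})$. Hence $\gamma$ converges exponentially in $C^\infty$ to a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\gamma^\eps$ be the solution of \eqref{scalar} for $f_\eps$. It exists for all time by Theorem \ref{t1}. The constant $C_0$ of Lemma \ref{low} can be taken independent of $\eps$, so the $\gamma^\eps$ are uniformly bounded and uniformly Lipschitz in space and time. Since $f\le H/n$, the functions $f_\eps$ decrease to $f$ as $\eps\downarrow0$. By comparison, $\gamma^\eps$ increases to a Lipschitz function $\gamma^0$.

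Let $\gamma$ be the smooth solution for $f$ on a compact interval $[0,T']$. It is a supersolution of the equation for $f_\eps$. Since $f_\eps\to f$ on compact subsets of $\Gamma$, for each $\tau>0$ the function $\gamma-\tau t$ is a subsolution when $\eps$ is small. Thus $\gamma-\tau t\le\gamma^\eps\le\gamma$, and $\gamma^0=\gamma$ on $[0,T']$.

The constants in Lemmas \ref{decay} and \ref{curv}(iii) do not depend on $\eps$. So for $t\ge t_1+1$ we have $\alpha|D\gamma^\eps|^2\le1$, $|\ka|\le C$ and $f_\eps\ge1/C_0$. The last two bounds give $f\ge c$, so the curvatures lie in a fixed compact subset of $\Gamma$. The higher estimates are then uniform in $\eps$ for $t\ge t_1+2$. There $\gamma^0$ is a smooth admissible solution with $\alpha|D\gamma^0|^2\le1$, and Theorem \ref{t2}(i) gives its convergence.
\end{proof}

\section{Proof Of Theorem \ref{t2}(ii)}

We use hypersurfaces in $\R^n\times\R$ which are invariant under $O(n)$, and describe them by profile curves in the half-plane $\{(r,z):r\ge0\}$. Let $\nu_\vartheta=(\cos\vartheta,\sin\vartheta)$ for $|\vartheta|<\pi/2$. At a point with $r>0$ and normal $\nu_\vartheta$, the principal curvatures are the curvature $\hat\ka$ of the profile and $\cos\vartheta/r$, the latter with multiplicity $n-1$.

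By \eqref{B}, $g(R)=f(R,1,\dots,1)$ increases to a finite limit $\bar f$. We have $g(R)\ge\min\{R,1\}$ and $\beta<1$. So for each $\eps>0$ there is $C_\eps$ with
\begin{equation}\label{g}
0\le g(R)^{-\beta}-\bar f^{-\beta}\le\eps+C_\eps/R\qquad(R>0).
\end{equation}

\emph{A convex body with an edge.} Choose $\sqrt{(1+\beta)/\alpha}<p<L'<L$, and set
\[
\vartheta_0=\arctan\frac{\alpha p}{1+\beta},\qquad\vartheta_1=\vartheta_0-\arctan p\in(-\tfrac\pi2,0).
\]
Let $\Omega$ be the convex hull of the orbit of $X_*=(\cos\vartheta_1,\sin\vartheta_1)$ and the ball of radius $(1+L'^2)^{-1/2}$ about the origin. This radius is smaller than $\cos(\vartheta_0-\vartheta_1)$. So for $\vartheta$ in an open interval $I'\ni\vartheta_0$, the maximum of $\ip\cdot{\nu_\vartheta}$ on $\Omega$ equals $\cos(\vartheta-\vartheta_1)$ and is attained only at $X_*$. Define
\[
S_*(\vartheta)=\cos^\alpha(\vartheta-\vartheta_1)\Big(\frac{\bar f\cos\vartheta}{\cos\vartheta_1}\Big)^{-\beta}.
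\]
At $\vartheta_0$ we compute
\begin{align*}
\frac{S_*''+S_*}{S_*}&=1+\beta-\alpha-\alpha p^2+\beta\tan^2\vartheta_0+(\alpha p-\beta\tan\vartheta_0)^2\\
&=(1+\beta-\alpha)\Big(1-\frac{\alpha p^2}{1+\beta}\Big)<0 .
\end{align*}
Hence there is a smooth $\phi\ge0$, supported in a compact interval $I\subset I'$, with
\begin{equation}\label{neg}
\int S_*(\phi''+\phi)\,d\vartheta=-1 .
\end{equation}

Let $M_0^j$ be smooth, uniformly convex, $O(n)$-invariant hypersurfaces converging to $\p\Omega$. Since $\limsup_j\max\rho/\min u\le\sqrt{1+L'^2}$, they satisfy $|D\log\rho_0|\le L$ for large $j$. Let $M^j_t$, $0\le t<T_j$, be the maximal smooth solutions of the unnormalized flow \eqref{flow}. They are $O(n)$-invariant by uniqueness. We claim that $T_j\to0$. By the beginning of Section 4, this proves the theorem.

Suppose instead that $\inf T_j>0$ along a subsequence. Put
\[
U_j(\vartheta,t)=\max_{M_t^j}\ip X{\nu_\vartheta},\qquad\Phi_j(t)=\int U_j(\phi''+\phi)\,d\vartheta .
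\]
As $U_j$ is the support function of a planar convex set, $U_j''+U_j$ is a nonnegative measure. Thus $\Phi_j\ge0$. Moreover $t_j=\Phi_j(0)^{1/2}$ is positive and tends to zero.

\emph{The convex hulls of $M_t^j$ converge to $\Omega$, uniformly for $t\le t_j$.} They contain $M_0^j$, since the flow expands. Suppose that $\Omega$ lies in an open ball $B_R(z)$, and let $C>(|z|+R+1)^\alpha(R+1)^\beta$. For large $j$ and $t\le1/C$ we have $M_t^j\subset B_{R+Ct}(z)$, because at a first contact the speed would be less than $C$. Since $\Omega$ is the intersection of such balls, the assertion follows.

Consequently, uniformly for $t\le t_j$, the points at which $U_j(\vartheta,t)$ is attained for $\vartheta\in I$ tend to $X_*$. Also, the mass of $U_j''+U_j$ on $I$ tends to zero uniformly, because the limit measure vanishes on $I'$.

\emph{The speed at these points.} For almost every $(\vartheta,t)$, the function $U_j$ is differentiable in $t$ and has a second order expansion in $\vartheta$. Let $b_j=U_j''+U_j$ be the pointwise value, which is the density of the absolutely continuous part of the measure. At a maximizing point the normal is $\nu_\vartheta$, and the speed equals $\p_tU_j$. Parametrize the profile by arclength as $c(\sigma)$, with $c(0)$ this point and $c'(0)=\p_\vartheta\nu_\vartheta$. Expanding $\ip{c(\sigma)}{\nu_{\vartheta+\tau}}\le U_j(\vartheta+\tau,t)$ to second order gives
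\[
2\sigma\tau-\hat\ka\sigma^2\le b_j\tau^2\qquad\text{for all }\sigma,\tau .
\]
So $\hat\ka>0$ and $1/\hat\ka\le b_j$. Since
\[
\p_tU_j=U_j^\alpha\Big(\frac{\cos\vartheta}r\Big)^{-\beta}g\Big(\frac{\hat\ka r}{\cos\vartheta}\Big)^{-\beta},
\]
inequality \eqref{g} yields $|\p_tU_j-S_*|\le o(1)+C\eps+CC_\eps b_j$ almost everywhere on $I\times[0,t_j]$. We know that $\int_Ib_j\,d\vartheta\to0$ uniformly in $t$, and $\eps$ is arbitrary. Hence \eqref{neg} gives
\[
\Phi_j(t_j)=t_j^2+(-1+o(1))\,t_j<0
\]
for large $j$. This contradicts $\Phi_j\ge0$ and completes the proof. \qed

\section{An Application To Prescribed Curvature Equations}

\begin{proof}[Proof of Theorem \ref{t4}]
Consider the family of all solutions with the given bounds. They satisfy \eqref{bounds} with a common $C_0$. At a zero of $Z$ with $|Av|\le2$, the equation and (Z1) give
\[
\nabla_vF=d_X\psi(v)+d_\nu\psi(Av)\le\Lambda ,
\]
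where $\Lambda$ depends only on the data. Given $\eps$, take $\theta$ from Lemma \ref{key} and fix $K_0>2C_0^2\theta^{-\theta}$.

For a given solution, (Z2) shows that $Z<0$ when $K$ is large. It also shows that $Z<0$ for small $s$, uniformly in $K$. Decrease $K$ towards $K_0$. A first zero of $Z$ would have $s<\theta$ by (Z1), and would contradict Lemma \ref{key}. Thus $Z\le0$ for $K=K_0$. By Lemma \ref{equi}, the gradients $D\gamma$ of the family are equicontinuous.

Now set $a^{ij}=F^{ij}$, $\cT=\sum F^{ii}\ge1$ and $\cL=-a^{ij}\nabla_i\nabla_j+d_\nu\psi(\nabla\,\cdot\,)$. Differentiating the equation once and using \eqref{ident} gives
\[
\cL u\ge u\,a^{ii}\ka_i^2-C,\qquad\cL(\tfrac12\rho^2)\le C-\cT .
\]
Differentiating it twice gives $F_{;11}\ge d_\nu\psi(\nabla h_{11})-C\ka_1^2$ when $\ka_1\ge1$. With \eqref{ident} and \eqref{second}, this yields \eqref{Lh} with $\mu S$ replaced by a constant. We also have $|\cL\tilde u|\le C_1\cT$ for the function $\tilde u$ of Lemma \ref{curv}, and $a^{11}\ka_1\ge c$ by \eqref{G}. These are the only facts used in the proof of Lemma \ref{curv}(i). That proof, applied at a maximum of $\log\ka_1-\log\chi+\frac N2\rho^2$ on $M$, bounds $\ka_1$. Since $H>0$, it bounds $|\ka|$.
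\end{proof}

\end{document}
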